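\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}

\begin{document}
\title[Eigenvalues and scalar curvature]{Upper bounds for Laplace eigenvalues
under a lower bound on the scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed spin $n$-manifold with non-zero Dirac index, we bound the first
eigenvalue of the Laplacian in terms of $n$, the volume and the minimum of the
scalar curvature. On a simply connected manifold with $n\geq5$, such a bound
holds if and only if there is no metric of positive scalar curvature.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq2$,
with Riemannian measure $\mu$ and scalar curvature $R$. We write
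$0=\lambda_0<\lambda_1\leq\lambda_2\leq\dots$ for the eigenvalues of $-\Delta$,
and $\mathcal N(V)$ for the number of negative eigenvalues of $-\Delta-V$, where
$V\in L^\infty(M)$ is real. Extending \cite{Kor} and \cite{GNY}, Grigor'yan,
Nadirashvili and Sire \cite{GNS} showed that
\begin{equation}\label{NV}
\mathcal N(V)\geq c\,\mu(M)^{1-n/2}\Big(\int_MV\,d\mu\Big)_+^{n/2}.
\end{equation}
For constant potentials this amounts to
\begin{equation}\label{lk}
\lambda_k\leq C\big(k/\mu(M)\big)^{2/n},\qquad k\geq1.
\end{equation}

For $n=2$ the constants are controlled by the topology of $M$, as in the
inequalities of Hersch \cite{Her} and Yang and Yau \cite{YY}. For $n\geq3$ they
depend on the conformal class, and $\lambda_1\mu(M)^{2/n}$ is unbounded on every
manifold \cite{CD}. The classical remedy is to assume
$\mathrm{Ric}\geq-\kappa$. Then (\ref{lk}) holds with $C=C(n)$ and an additional
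term $C\kappa$ (see \cite{Buser}, and also \cite{Cheng}). We ask whether a lower
bound on the \emph{scalar} curvature is enough. The answer turns out to depend
on the topology of $M$.

Assume that $M$ is spin. By a \emph{twisted spinor bundle} we mean the tensor
product $S$ of the spinor bundle with the flat bundle given by a unitary
representation of $\pi_1(M)$ in a separable Hilbert space. Let $D$ be the Dirac
operator of $S$, and set
\begin{equation}\label{K}
K=\inf_{S,\psi}\frac{\int_M|D\psi|^2d\mu}{\int_M|\psi|^2d\mu}-\frac14\min_MR,
\end{equation}
where $\psi$ runs over the non-zero smooth sections of all such bundles. The
Lichnerowicz inequality says that $K\geq0$. The principal result of this paper
bounds $\lambda_1$ by this defect.

\begin{theorem}\label{main}
There is a constant $C=C(n)$ such that, on any closed connected spin manifold,
\begin{equation}\label{l1}
\lambda_1\leq C\big(K+\mu(M)^{-2/n}\big).
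\end{equation}
Moreover, for any $v>0$ there is a Lipschitz function $u\not\equiv0$ with
\begin{equation}\label{FK}
\mu\{u\neq0\}\leq v\quad\text{and}\quad
\int_M|\nabla u|^2d\mu\leq C\big(K+v^{-2/n}\big)\int_Mu^2d\mu.
\end{equation}
\end{theorem}

If $\hat A(M)\neq0$ or, more generally, the $\alpha$-invariant of $M$ is
non-zero, then every metric has a harmonic spinor \cite{Hit}, so the infimum in
(\ref{K}) is zero. The infimum is also zero whenever the Rosenberg index of $M$
in $KO_n(C^*_{\max}\pi_1(M))$ is non-zero. Indeed, the Dirac operator with
coefficients in $C^*_{\max}\pi_1(M)$ is then not invertible, and a faithful
representation of this algebra preserves its spectrum. This covers all
enlargeable spin manifolds \cite{HS}, for example tori and their connected sums
with arbitrary spin manifolds. In all these cases we obtain, for every metric
and every $\kappa\geq0$,
\begin{equation}\label{scal}
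R\geq-\kappa\quad\Longrightarrow\quad
\lambda_1\leq C\big(\kappa+\mu(M)^{-2/n}\big).
\end{equation}
The first term cannot be dropped for $n\geq3$ by \cite{CD}, and flat tori and
Ricci-flat K3 surfaces show that the second is needed.

When $\lambda_1$ is large compared with $K$, the rest of the spectrum is
controlled as well, with no dependence on the conformal class.

\begin{theorem}\label{count}
For any $A\geq1$ there is $c=c(n,A)>0$ with the following property. If $M$ is
spin and $K\leq c\lambda_1$, then \emph{(\ref{NV})} holds with this $c$ for
every potential, possibly changing sign, such that
$\mu(M)\|V\|_{L^\infty}\leq A\int_MV\,d\mu$. In particular, there is $C=C(n)$
such that either $\lambda_1\leq CK$, or \emph{(\ref{lk})} holds for all $k$.
\end{theorem}

Let $q_t(x,y)$ be the heat kernel of $\Delta$. Cheeger and Yau \cite{CY} proved
that $q_t(y,y)\geq(4\pi t)^{-n/2}$ if $\mathrm{Ric}\geq0$. This bound survives
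at most points, with its sharp constant, up to an error governed by $K$.

\begin{theorem}\label{heat}
If $M$ is spin then, for all $t>0$,
\[
\frac1{\mu(M)}\int_M\big(1-(4\pi t)^{n/2}q_t(y,y)\big)_+^2\,d\mu(y)
\leq C(n)\,K\big(t+\lambda_1^{-1}\big).
\]
\end{theorem}

The next result shows that (\ref{scal}) does require a topological hypothesis.

\begin{theorem}\label{psc}
Let $n\geq5$ and let $M$, spin or not, admit a metric of positive scalar
curvature. Then $\lambda_1\mu(M)^{2/n}$ is unbounded on the set of such metrics.
\end{theorem}

By Gromov and Lawson \cite{GL} and Stolz \cite{Stolz}, a closed simply connected
manifold of dimension $n\geq5$ with no metric of positive scalar curvature is
spin and has non-zero $\alpha$-invariant. Theorems \ref{main} and \ref{psc}
therefore answer our question completely for such manifolds.

\begin{corollary}
Let $M$ be simply connected and $n\geq5$. Then \emph{(\ref{scal})} holds for
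all metrics on $M$ with some constant $C$ if and only if $M$ has no metric of
positive scalar curvature. In that case one can take $C=C(n)$.
\end{corollary}

For instance, (\ref{scal}) fails on the standard sphere $S^9$ and holds on
Hitchin's exotic $9$-spheres \cite{Hit}. We do not know whether (\ref{scal})
holds on every manifold without positive scalar curvature, since our proof needs
the Dirac operator.

The closest earlier result is that of B\"ar and Dahl
\cite[Corollary 2.5 and its proof]{BD}. Using a lemma of Gallot and Meyer, they
bounded $\lambda_1$ under the assumptions $|R|\leq1$ and
$|\hat A(M)|>2^{n/2-1}$. Their argument needs more harmonic spinors than the
rank of the half-spinor bundle, so it does not apply to tori, K3 surfaces or
exotic spheres, and it does not involve the volume. Sharp bounds by the scalar
curvature for the bottom of the spectrum of the universal cover are due to
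Davaux \cite{Dav} and to Wang and Zhu \cite{WZ}. There the test function is the
length of an almost harmonic spinor. On $M$ itself this length may be constant,
so it gives no information about $\lambda_1$.

We work instead with the spinor heat kernel. It obeys derivative formulas of
Bismut type in which only the scalar curvature appears, as shown by Driver and
Thalmaier \cite{DT}. From these we deduce a version of the Li--Yau inequality
\cite{LY} with an error term in $L^1$, and we show that a single almost harmonic
spinor makes the errors summable over all scales.

\section{A spinor heat kernel}\label{SecK}

Let $M$ be spin and fix a twisted spinor bundle $S$. We denote by
$\langle\cdot,\cdot\rangle$ the real part of its inner product. Clifford
multiplication by a vector $e$ is skew-symmetric and $|e\cdot s|=|e||s|$. Hence
$|Ds|\leq\sqrt n\,|\nabla s|$. Put $W=\frac14(R-\min R)\geq0$. By the
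Lichnerowicz formula,
\[
H:=D^2-\tfrac14\min R=\nabla^*\nabla+W,
\]
and $H$ commutes with $D$. The standard facts about $e^{-tH}$ used below
(smoothness of the kernel, It\^o's formula and the Feynman--Kac formula) remain
valid when $S$ has infinite rank. To see this, lift to the universal cover,
where the flat factor is trivial and the heat kernel and its derivatives have
Gaussian decay. No constant will depend on $S$. Integrals with no indicated
measure are taken over $M$ against $\mu$.

Fix $y\in M$ and a unit vector $\xi\in S_y$. Let $p=p_t(y,\cdot)$ be the heat
kernel of the scalar operator $-\Delta+W$, so that $0<p\leq q_t(y,\cdot)$ and
$\int p\leq1$. Let $\Psi=\Psi_t$ solve $\partial_t\Psi=-H\Psi$ with the point
mass $\xi$ at $y$ as initial value, that is,
\[
\int\langle\Psi_t,\varphi\rangle=\langle\xi,(e^{-tH}\varphi)(y)\rangle
\quad\text{for all smooth sections }\varphi.
\]
Define
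\[
\sigma=\Psi/p,\qquad\ell=\log\big((4\pi t)^{n/2}p\big),\qquad
\delta(t)=1-\int p|\sigma|^2 .
\]
The Feynman--Kac formula gives $|\sigma|\leq1$, and therefore
\begin{equation}\label{d0}
0\leq\int p\,(1-|\sigma|^2)\leq\delta\leq1.
\end{equation}

Set $\mathcal L=\partial_t-\Delta-2\nabla\ell\cdot\nabla$. From
$\partial_tp=\Delta p-Wp$ we get, for any smooth function $f(t,x)$,
\begin{equation}\label{ddt}
\frac d{dt}\int pf=\int p\,(\mathcal Lf-Wf).
\end{equation}
We also have
$\partial_t\sigma=-\nabla^*\nabla\sigma+2\nabla_{\nabla\ell}\sigma$ and
$\partial_t\ell=\frac n{2t}+\Delta\ell+|\nabla\ell|^2-W$, whence
\begin{equation}\label{L}
\mathcal L|\sigma|^2=-2|\nabla\sigma|^2,\qquad
\mathcal L\ell=\frac n{2t}-W-|\nabla\ell|^2 .
\end{equation}

\begin{lemma}\label{Lemd}
We have $\delta(0+)=0$ and
$\delta'=\int p\,\big(2|\nabla\sigma|^2+W|\sigma|^2\big)\geq0$.
\end{lemma}

\begin{proof}
The formula for $\delta'$ follows from (\ref{ddt}) and (\ref{L}). For any smooth
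section $\varphi$, the inequality $\int p|\sigma-\varphi|^2\geq0$ reads
\begin{equation}\label{test}
1-\delta(t)\geq2\langle\xi,(e^{-tH}\varphi)(y)\rangle-\int p|\varphi|^2 .
\end{equation}
If $\varphi(y)=\xi$, the right hand side tends to $1$ as $t\to0$.
\end{proof}

For $T>0$ put
\begin{equation}\label{eta}
\eta=\int_0^T\sqrt{T/t}\;\delta'(t)\,dt
=\delta(T)+\frac{\sqrt T}2\int_0^Tt^{-3/2}\delta(t)\,dt\in[0,\infty],
\end{equation}
where the two expressions agree by Tonelli's theorem. Given a smooth section
$\psi$ and a point $y$ with $\psi(y)\neq0$, we write $\delta_y$ and $\eta_y$ for
these quantities with $\xi=\psi(y)/|\psi(y)|$. If $\psi(y)=0$ we set
$\eta_y=\infty$, with the convention $0\cdot\infty=0$.

\begin{lemma}\label{Lemav}
For any $K'>K$ there are a bundle $S$ and a smooth section $\psi$ with
$\int|\psi|^2=1$ such that, for all $T>0$,
\begin{equation}\label{av}
\int\eta_y\,|\psi(y)|^2\,d\mu(y)\leq4K'T
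\end{equation}
and
\begin{equation}\label{av2}
\frac1{\mu(M)}\int\min(1,\eta_y)\,d\mu(y)\leq8K'\big(T+\lambda_1^{-1}\big).
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{K}) we can choose $S$ and $\psi$ with $\int|\psi|^2=1$ and
$\int\langle H\psi,\psi\rangle\leq K'$. Apply (\ref{test}) to
$\varphi=\psi/|\psi(y)|$, multiply by $|\psi(y)|^2$, and integrate in $y$ over
$\{\psi\neq0\}$. Since $\int p_t(y,x)\,d\mu(y)\leq1$ and $e^{-tH}\geq1-tH$, we
obtain
\[
\int_{\{\psi\neq0\}}\delta_y(t)\,|\psi(y)|^2\,d\mu(y)
\leq2-2\int\langle\psi,e^{-tH}\psi\rangle\leq2K't .
\]
Together with (\ref{eta}) this gives (\ref{av}).

By Kato's inequality, $\int|\nabla|\psi||^2\leq K'$. Hence the number
$m=\mu(M)^{-1/2}\int|\psi|\in[0,1]$ satisfies $1-m^2\leq K'/\lambda_1$, and
\[
\int\big(|\psi|-\mu(M)^{-1/2}\big)^2=2(1-m)\leq2K'/\lambda_1 .
\]
Now (\ref{av2}) follows from (\ref{av}) and the pointwise inequality
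$\mu(M)^{-1}\leq2|\psi|^2+2(|\psi|-\mu(M)^{-1/2})^2$.
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{count} and \ref{heat}}

All three theorems rest on the next lemma. It says that, if $\eta$ is small,
then heat started at $y$ is at least about as concentrated as it would be in
$\mathbb R^n$.

\begin{lemma}\label{crucial}
Let $G\in C^\infty(\mathbb R)$ be non-negative and non-decreasing, with $G,G',G''$
bounded, and set $G_*=\pi^{-n/2}\int_{\mathbb R^n}G(-|z|^2)e^{-|z|^2}dz$. Then,
for $0<t\leq T$,
\begin{equation}\label{conc}
\int p|\sigma|^2G(\ell)\geq G_*-C\big(\eta+\sqrt\eta\big),
\end{equation}
where $C$ depends only on $n$ and $G$. Furthermore,
\begin{equation}\label{fisher}
I(t):=\int p|\sigma|^2|\nabla\ell|^2\leq\frac nt+n\delta'(t).
\end{equation}
\end{lemma}

\subsection{Proofs of the theorems assuming Lemma \ref{crucial}}

We first construct test functions. Fix $\varepsilon\in(0,1)$ and a smooth
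non-decreasing function $\chi$ that equals $0$ on $(-\infty,-n/\varepsilon-1]$
and $1$ on $[-n/\varepsilon,\infty)$. For $t\in[T/2,T]$ consider the Lipschitz
function
\[
u_t=\sqrt p\;|\sigma|\,\chi(\ell).
\]
We claim that there are $\eta_0\in(0,1)$ and $C_1$, depending only on $n$ and
$\varepsilon$, such that $\eta\leq\eta_0$ implies
\begin{gather}
\int u_t^2\geq1-\varepsilon,\qquad
\frac2T\int_{T/2}^T\Big(\int|\nabla u_t|^2\Big)dt\leq\frac{C_1}T,\label{u1}\\
u_t^2\leq p,\qquad u_t\leq C_1T^{n/4}p,\qquad
\mu\{u_t\neq0\}\leq C_1T^{n/2}.\label{u2}
\end{gather}
The mean of $|z|^2$ for the measure $\pi^{-n/2}e^{-|z|^2}dz$ is $n/2$. By
Markov's inequality, $G=\chi^2$ satisfies $G_*\geq1-\varepsilon/2$, and
(\ref{conc}) gives the first inequality in (\ref{u1}). Next,
$|\nabla u_t|\leq\sqrt p\,(|\nabla\sigma|+C|\sigma||\nabla\ell|)$. By
(\ref{fisher}) and Lemma \ref{Lemd} we get
$\int|\nabla u_t|^2\leq C(1/t+\delta')$, and the second inequality follows
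because $0\leq\delta\leq1$. Finally, where $u_t\neq0$ we have
$p\geq e^{-n/\varepsilon-1}(4\pi T)^{-n/2}$. Together with $|\sigma|\leq1$ and
$\int p\leq1$, this gives (\ref{u2}).

\begin{proof}[Proof of Theorem \ref{main}]
Take $\varepsilon=1/2$, $K'=K+v^{-2/n}$ and
\[
T=\min\big(\eta_0/4,\,C_1^{-2/n}\big)/K'.
\]
By (\ref{av}) there is a point $y$ with $\eta_y\leq\eta_0$. By (\ref{u1}), one
of the corresponding functions $u=u_t$ satisfies
$\int|\nabla u|^2\leq(2C_1/T)\int u^2$. By (\ref{u2}) we have
$\mu\{u\neq0\}\leq C_1T^{n/2}\leq v$. This proves (\ref{FK}).

Now let $v=\mu(M)/2$ and let $\bar u$ be the mean value of $u$. The
Cauchy--Schwarz inequality gives $\int(u-\bar u)^2\geq\frac12\int u^2$, so
(\ref{l1}) follows by using $u-\bar u$ as a test function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Let $\bar V$ be the mean value of $V$. We may assume that $\bar V>0$, and then
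the constant test function shows that $\mathcal N(V)\geq1$. For small $c$, the
hypothesis $K\leq c\lambda_1$ and (\ref{l1}) give
$\lambda_1\leq2C\mu(M)^{-2/n}$. This settles the case $\bar V\leq\lambda_1$.

Let $\bar V>\lambda_1$. Take $\varepsilon=1/(8A)$, $T=4C_1/\bar V$ and
$K'=2c\lambda_1$. If $c=c(n,A)$ is small enough then, by (\ref{av2}), the set
$\Omega=\{y:\eta_y\leq\eta_0\}$ has measure at least $(1-\varepsilon)\mu(M)$.
Denote by $u_{y,t}$ the test functions with base point $y$, and by $\omega$ the
measure $\frac2T\,dt\,d\mu(y)$ on $[T/2,T]\times\Omega$. The density
$\rho(x)=\int u_{y,t}^2(x)\,d\omega$ satisfies $0\leq\rho\leq1$ by (\ref{u2}),
and $\int(1-\rho)\leq2\varepsilon\mu(M)$ by (\ref{u1}). Writing
$Q(u)=\int(|\nabla u|^2-Vu^2)$, we obtain
\begin{equation}\label{tr}
\int Q(u_{y,t})\,d\omega
\leq\Big(\frac{C_1}T-\bar V+2\varepsilon A\bar V\Big)\mu(M)
=-\frac12\bar V\mu(M).
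\end{equation}

Let $f_1,\dots,f_{\mathcal N(V)}$ be orthonormal eigenfunctions of $-\Delta-V$
with negative eigenvalues. These eigenvalues are at least $-A\bar V$, so
$Q(u)\geq-A\bar V\sum_j(\int uf_j)^2$. By (\ref{u2}),
\[
\Big|\int u_{y,t}f_j\Big|\leq C_1T^{n/4}\big(e^{t(\Delta-W)}|f_j|\big)(y),
\]
and $e^{t(\Delta-W)}$ is a contraction in $L^2$. Thus the left hand side of
(\ref{tr}) is at least $-A\bar VC_1^2T^{n/2}\mathcal N(V)$. We conclude that
$\mathcal N(V)\geq\mu(M)T^{-n/2}/(2AC_1^2)$, which is (\ref{NV}).

For the last assertion take $A=1$ and $V\equiv\lambda_k$, so that
$\mathcal N(V)\leq k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{heat}]
Choose $G$ in Lemma \ref{crucial} so that $G(s)=e^s$ for $s\leq0$ and
$G(s)\leq e^s$ for all $s$. Then $G_*=2^{-n/2}$. With $T=t/2$ we have
\[
(4\pi t)^{n/2}q_t(y,y)\geq(8\pi T)^{n/2}\int p_T^2
=2^{n/2}\int p_T\,e^{\ell(T,\cdot)}\geq1-C\big(\eta_y+\sqrt{\eta_y}\big).
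\]
Hence $(1-(4\pi t)^{n/2}q_t(y,y))_+^2\leq C\min(1,\eta_y)$. It remains to apply
(\ref{av2}) and let $K'\to K$.
\end{proof}

\subsection{Two auxiliary results}

Let $X_t$ be the Brownian motion generated by $\Delta$ and started at $y$. Let
$U_t$ be the stochastic parallel transport along it, in $TM$ and in $S$, and let
$B_t=\sum_iB^i_te_i\in T_yM$ be its anti-development, where $\{e_i\}$ is an
orthonormal basis (see \cite{Hsu}). Thus $B$ is a Euclidean Brownian motion with
$dB^i\,dB^k=2\delta_{ik}\,dt$. Set $w_t=\exp(-\int_0^tW(X_s)\,ds)\leq1$, and
define $S_y$-valued martingales by the It\^o integrals
\[
Z^0_t=\xi,\qquad Z^j_t=\sum_i\int_0^te_i\cdot Z^{j-1}_s\,dB^i_s\quad(j=1,2).
\]
The It\^o isometry gives
\begin{equation}\label{mom}
\E|Z^1_t|^2=2nt,\qquad\E|Z^2_t|^2=2n^2t^2 .
\end{equation}
Moreover,
\[
d|Z^1|^2=2\sum_i\langle Z^1,e_i\cdot\xi\rangle\,dB^i+2n\,dt,\qquad
d\langle Z^2,\xi\rangle=-\sum_i\langle Z^1,e_i\cdot\xi\rangle\,dB^i,
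\]
so that almost surely
\begin{equation}\label{path}
|Z^1_t|^2+2\langle Z^2_t,Z^0_t\rangle=2nt .
\end{equation}

The next lemma is a derivative formula of the kind established in \cite{DT}. We
include the short proof.

\begin{lemma}\label{LemB}
For $j=0,1,2$, any $t>0$ and any smooth section $\varphi$,
\[
\E\big[w_t\langle U_tZ^j_t,\varphi(X_t)\rangle\big]
=\frac{(-2t)^j}{j!}\int\langle D^j\Psi_t,\varphi\rangle .
\]
\end{lemma}

\begin{proof}
Put $\varphi_s=e^{-sH}\varphi$. By It\^o's formula,
$m_s=w_sU_s^{-1}\varphi_{t-s}(X_s)$ is a bounded martingale on $[0,t]$, with
\[
dm_s=w_s\sum_iU_s^{-1}\big(\nabla_{U_se_i}\varphi_{t-s}\big)\,dB^i_s .
\]
We must compute $\E\langle Z^j_t,m_t\rangle$. For $j=0$ it equals
$\langle\xi,m_0\rangle$, as claimed. Let $j\geq1$. Since Clifford multiplication
is skew-symmetric and parallel,
\begin{align*}
\E\langle Z^j_t,m_t\rangle
&=2\int_0^t\E\Big[w_s\sum_i\big\langle e_i\cdot Z^{j-1}_s,\,
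U_s^{-1}\nabla_{U_se_i}\varphi_{t-s}\big\rangle\Big]ds\\
&=-2\int_0^t\E\big[w_s\langle U_sZ^{j-1}_s,(D\varphi_{t-s})(X_s)\rangle\big]\,ds .
\end{align*}
By induction, and because $D$ is symmetric and commutes with $H$, the last
expectation equals
\[
\frac{(-2s)^{j-1}}{(j-1)!}\int\langle D^{j-1}\Psi_s,D\varphi_{t-s}\rangle
=\frac{(-2s)^{j-1}}{(j-1)!}\int\langle D^j\Psi_t,\varphi\rangle .
\]
Integration in $s$ finishes the proof.
\end{proof}

If $\sigma$ is a parallel unit spinor, the left hand side of (\ref{LY}) below
equals $-p\,\Delta\log p$. So the next lemma is a substitute for the Li--Yau
inequality $-\Delta\log p\leq n/(2t)$.

\begin{lemma}\label{LemLY}
For any $t>0$ we have
\begin{equation}\label{DPsi}
\int\frac{|D\Psi|^2}p\leq\frac n{2t},
\end{equation}
and there is a function $r\geq0$ with $\int r\leq n\sqrt{\delta(t)}/t$ such that
\begin{equation}\label{LY}
\frac{|D\Psi|^2}p+\langle D^2\Psi,\sigma\rangle\leq\frac n{2t}\,p+r
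\quad\text{a.e. on }M.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathbb P$ be the law of the Brownian motion. Under the finite measure
$w_t\mathbb P$, the point $X_t$ has distribution $p\,d\mu$. Denote by $\E_x$ the
conditional expectation for this measure given $X_t=x$, and put
$Y_j=U_tZ^j_t\in S_{X_t}$. Lemma \ref{LemB} says that, for almost all $x$,
\[
\E_xY_0=\sigma,\qquad\E_xY_1=-2t\,\frac{D\Psi}p,\qquad
\E_xY_2=2t^2\,\frac{D^2\Psi}p .
\]
By Jensen's inequality, $w_t\leq1$ and (\ref{mom}), we have
$\int p\,|\E_xY_1|^2\leq2nt$, which is (\ref{DPsi}).

Since $U_t$ is an isometry, (\ref{path}) implies
\[
|Y_1|^2+2\langle Y_2,\sigma(X_t)\rangle\leq2nt+2|Y_2|\,|Y_0-\sigma(X_t)| .
\]
Apply $\E_x$, use Jensen's inequality in the first term, and multiply by
$p/(4t^2)$. This gives (\ref{LY}) with
\[
r=\frac p{2t^2}\,\E_x\big[|Y_2|\,|Y_0-\sigma|\big].
\]
As $|Y_0|=1$, we have $\E_x|Y_0-\sigma|^2=1-|\sigma|^2$. The Cauchy--Schwarz
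inequality, (\ref{mom}) and (\ref{d0}) now give
\[
\int r\leq\frac1{2t^2}\,(2n^2t^2)^{1/2}\,\delta^{1/2}\leq\frac{n\sqrt\delta}t.
\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{crucial}}

Put $a=\nabla\ell\cdot\sigma$ (Clifford product) and $b=D\sigma$, so that
\[
D\Psi=p\,(a+b),\qquad\int p|a|^2=I,\qquad
\int p|b|^2\leq n\int p|\nabla\sigma|^2\leq\frac n2\,\delta' .
\]
Then (\ref{fisher}) follows from $|a|^2\leq2|a+b|^2+2|b|^2$ and (\ref{DPsi}).

Let $\mathcal E(t)$ be the left hand side of (\ref{conc}). Below, $G$ and its
derivatives are evaluated at $\ell$. By (\ref{ddt}) and (\ref{L}),
\begin{align*}
\mathcal E'={}&\int p\,\Big(\frac n{2t}G'|\sigma|^2-(G'+G'')|a|^2\Big)\\
&-\int p\,\Big((G+G')W|\sigma|^2+2G|\nabla\sigma|^2
+2G'\,\nabla|\sigma|^2\cdot\nabla\ell\Big).
\end{align*}
We have $\big|\nabla|\sigma|^2\cdot\nabla\ell\big|\leq2|\nabla\sigma||a|$. By
Lemma \ref{Lemd}, the second integral is therefore at most
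$C(\delta'+\sqrt{I\delta'})$.

To estimate the first integral, multiply (\ref{LY}) by $G'\geq0$ and integrate
over $M$. Since
\[
\int\langle D^2\Psi,G'\sigma\rangle=\int\langle D\Psi,D(G'\sigma)\rangle
=\int p\,\langle a+b,\;G''a+G'b\rangle,
\]
we obtain
\begin{multline*}
\int p\,\Big((G'+G'')|a|^2+(3G'+G'')\langle a,b\rangle+2G'|b|^2\Big)\\
\leq\frac n{2t}\int pG'+\frac{C\sqrt\delta}t .
\end{multline*}
On the left, the third term is non-negative, and the integral of the second is
at most $C\sqrt{I\delta'}$ in absolute value. Consequently,
\[
\mathcal E'\geq-\frac n{2t}\int pG'(1-|\sigma|^2)
-C\Big(\delta'+\sqrt{I\delta'}+\frac{\sqrt\delta}t\Big).
\]
Using (\ref{d0}), $\delta\leq\sqrt\delta$ and (\ref{fisher}), we arrive at
\begin{equation}\label{mono}
\mathcal E'\geq-C\Big(\delta'+\sqrt{\delta'/t}+\frac{\sqrt\delta}t\Big).
\end{equation}

By (\ref{eta}) we have $\delta(t)\leq\eta\sqrt{t/T}$ for $t\leq T$. Hence
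$\int_0^T\delta'\,dt\leq\eta$ and $\int_0^T\sqrt\delta\,dt/t\leq4\sqrt\eta$.
Also,
\[
\int_0^T\sqrt{\delta'/t}\;dt
\leq\Big(\int_0^T\frac{\delta'\,dt}{\sqrt t}\Big)^{1/2}
\Big(\int_0^T\frac{dt}{\sqrt t}\Big)^{1/2}=\sqrt{2\eta}.
\]
Integrating (\ref{mono}), we find that
$\mathcal E(t)\geq\mathcal E(s)-C(\eta+\sqrt\eta)$ for $0<s<t\leq T$.

It remains to let $s\to0$. By (\ref{d0}),
$\mathcal E(s)\geq\int p_sG-C\delta(s)$, and $\delta(s)\to0$. By the short time
asymptotics of the heat kernel, $\ell(s,\exp_y(2\sqrt s\,z))\to-|z|^2$ locally
uniformly in $z\in T_yM$. Since $G\geq0$, Fatou's lemma gives
$\liminf_{s\to0}\mathcal E(s)\geq G_*$. This proves (\ref{conc}). \qed

\section{Proof of Theorem \ref{psc}}

Let $n\geq5$, $\beta=\frac{2n}{n-2}$ and $c_n=\frac{n-2}{4(n-1)}$. For a closed,
possibly disconnected, Riemannian $n$-manifold $(N,h)$, let
$L_h=-\Delta+c_nR$ be the conformal Laplacian, $Q_h$ its quadratic form, and
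$\nu_0(h)\leq\nu_1(h)\leq\dots$ its eigenvalues. Recall that a metric
$h'=\phi^{\beta-2}h$ satisfies
\begin{equation}\label{conf}
d\mu_{h'}=\phi^\beta d\mu_h,\qquad Q_{h'}(u)=Q_h(\phi u),\qquad
c_nR_{h'}=\phi^{1-\beta}L_h\phi .
\end{equation}
Given $a,\Lambda>0$, set
\[
J_h(u)=Q_h(u)+a\int_N\Big(\frac2\beta|u|^\beta-u^2\Big)d\mu_h
\]
and consider the conditions
\begin{equation}\label{P}
R_h>0,\qquad\nu_1(h)>a,\qquad\inf_{u\in W^{1,2}(N)}J_h(u)<-\Lambda .
\end{equation}
The following lemma is a variant of the surgery theorem of B\"ar and Dahl
\cite[Theorem 3.1]{BD}, and we follow their method.

\begin{lemma}\label{Lemsurg}
If $(N,h)$ satisfies \emph{(\ref{P})}, then so does some metric on any manifold
obtained from $N$ by a surgery of codimension at least $3$.
\end{lemma}

\begin{proof}
Let $d$ be the distance to the surgery sphere. Take a smooth function
$0\leq\zeta\leq1$ that equals $1$ near this sphere, and put
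$\phi=1+3aL_h^{-1}\zeta\geq1$. As the support of $\zeta$ shrinks to the sphere,
$\phi\to1$ uniformly, by the elliptic $L^p$ estimates. By (\ref{conf}), the
metric $\phi^{\beta-2}h$ then still satisfies (\ref{P}), and it has $c_nR>2a$
near the sphere. So we may assume that $c_nR_h>2a$ on $\{d\leq r_0\}$ for some
small $r_0>0$.

For any $r<r_0$, the Gromov--Lawson construction gives a metric $h_r$ on the new
manifold that coincides with $h$ on $\{d\geq r\}$ and has $c_nR>2a$ on the rest
(see \cite[proof of Theorem A]{GL} and \cite[proof of Theorem 3.1]{RS}; this is
the form used in \cite{BD}). Let $\theta$ be the Lipschitz function that is $0$
on the new part, $\pi/2$ on $\{d\geq r_0\}$, and affine in $\log d$ in between.
Then
\begin{equation}\label{IMS}
Q_{h_r}(u)=Q_h(u\sin\theta)+Q_{h_r}(u\cos\theta)-\int|\nabla\theta|^2u^2\,d\mu_h .
\end{equation}
Since the codimension is at least $3$, we have
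$\operatorname{div}(d^{-1}\nabla d)\geq\frac12d^{-2}$ near the sphere. Multiply
this by $u^2$ and by the square of a fixed cutoff function, and integrate by
parts over $\{d>r\}$. The boundary term at $d=r$ is non-positive, so we get the
Hardy inequality
\[
\int_{\{r<d<r_0\}}d^{-2}u^2\,d\mu_h
\leq C\int_{\{d>r\}}\big(|\nabla u|^2+u^2\big)d\mu_h
\]
with $C$ independent of $r$. As $|\nabla\theta|\leq\pi/(2d\log(r_0/r))$, the
last integral in (\ref{IMS}) is $o(1)\,(Q_{h_r}(u)+\|u\|_{L^2}^2)$ as $r\to0$,
uniformly in $u$. Furthermore,
$Q_{h_r}(u\cos\theta)\geq2a\|u\cos\theta\|_{L^2}^2$ for all $u$, and
$Q_h(u\sin\theta)\geq\nu_1(h)\|u\sin\theta\|_{L^2}^2$ for $u$ in a subspace of
codimension at most one. Therefore
\[
\liminf_{r\to0}\nu_1(h_r)\geq\min(\nu_1(h),2a)>a .
\]
Finally, for a fixed $u\in C^\infty(N)$ we have $u\sin\theta\to u$ in
$W^{1,2}(N)$, so $J_{h_r}(u\sin\theta)\to J_h(u)$. Thus $h_r$ satisfies
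(\ref{P}) for small $r$.
\end{proof}

There are $c_0>0$ and closed oriented hyperbolic surfaces $\Sigma$ of
arbitrarily large area with $\lambda_1(\Sigma)\geq c_0$ (see \cite{BBD}). Fix
$a=\frac12\min\big(c_0,\frac2{n-3}\big)$, and let $\Lambda$ be arbitrary.
Consider $N_0=\Sigma\times S^{n-2}$, where the radius of the round sphere is
chosen so that $c_nR=a/2$. The sphere has scalar curvature greater than $2$, so
its first non-zero eigenvalue exceeds $\frac2{n-3}$. Hence $\nu_1>a$ on $N_0$.
On a constant function $s>0$, the functional $J$ equals
$a(\frac2\beta s^\beta-\frac12s^2)\mu(N_0)$. This is less than $-\Lambda$ if $s$
is small and the area of $\Sigma$ is then taken large.

Give $M$ a metric of positive scalar curvature, scaled so that $c_nR>a$. Then
the disjoint union $N_0\sqcup M$ satisfies (\ref{P}). The manifold $N_0$ bounds
the spin manifold $\Sigma\times D^{n-1}$, so it is spin bordant to $S^n$. Since
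$S^n$ is simply connected and $n\geq5$, it is obtained from $N_0$ by finitely
many surgeries of codimension at least $3$ \cite[proof of Theorem B]{GL}. One
more such surgery turns $S^n\sqcup M$ into $S^n\#M=M$. By Lemma \ref{Lemsurg},
$M$ carries a metric $h$ that satisfies (\ref{P}).

The functional $J_h$ is coercive and weakly lower semicontinuous on
$W^{1,2}(M)$, and it does not increase when $u$ is replaced by $\min(|u|,1)$.
So it has a minimizer $\phi$ with $0\leq\phi\leq1$, and $\phi\not\equiv0$ by
(\ref{P}). This minimizer solves
\begin{equation}\label{EL}
L_h\phi=a\phi\,(1-\phi^{\beta-2}),
\end{equation}
and hence is positive and smooth. At a maximum point of $\phi$ we have
$L_h\phi>0$, so $\phi<1$ everywhere. By (\ref{conf}), the metric
$g=\phi^{\beta-2}h$ has positive scalar curvature. By (\ref{EL}),
\[
-\Lambda>J_h(\phi)=-a\Big(1-\frac2\beta\Big)\int_M\phi^\beta d\mu_h
=-\frac{2a}n\,\mu_g(M).
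\]
Using (\ref{EL}) once more, we have for any smooth function $f$
\begin{align*}
\int_M|\nabla f|_g^2\,d\mu_g
&=Q_h(\phi f)-\int_Mf^2\phi\,L_h\phi\,d\mu_h\\
&=\Big(Q_h(\phi f)-a\int_M\phi^2f^2\,d\mu_h\Big)+a\int_Mf^2\,d\mu_g .
\end{align*}
Since $\nu_1(h)>a$, the expression in brackets is non-negative for $f$ in a
subspace of codimension one. Therefore $\lambda_1(g)\geq a$, while
$\mu_g(M)>n\Lambda/(2a)$. As $a$ is fixed and $\Lambda$ is arbitrary, the
theorem is proved. \qed

{\footnotesize
\begin{thebibliography}{99}

\bibitem{BD} \textbf{B\"ar C., Dahl M.}, Small eigenvalues of the conformal
Laplacian, \textsl{Geom. Funct. Anal.} \textbf{13} (2003) 483--508.

\bibitem{Buser} \textbf{Buser P.}, A note on the isoperimetric constant,
\textsl{Ann. Sci. \'Ecole Norm. Sup.} \textbf{15} (1982) 213--230.

\bibitem{BBD} \textbf{Buser P., Burger M., Dodziuk J.}, Riemann surfaces of
large genus and large $\lambda_1$, \textsl{Lecture Notes in Math.}
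\textbf{1339} (1988) 54--63.

\bibitem{CY} \textbf{Cheeger J., Yau S.-T.}, A lower bound for the heat kernel,
\textsl{Comm. Pure Appl. Math.} \textbf{34} (1981) 465--480.

\bibitem{Cheng} \textbf{Cheng S.-Y.}, Eigenvalue comparison theorems and its
geometric applications, \textsl{Math. Z.} \textbf{143} (1975) 289--297.

\bibitem{CD} \textbf{Colbois B., Dodziuk J.}, Riemannian metrics with large
$\lambda_1$, \textsl{Proc. Amer. Math. Soc.} \textbf{122} (1994) 905--906.

\bibitem{Dav} \textbf{Davaux H.}, An optimal inequality between scalar curvature
and spectrum of the Laplacian, \textsl{Math. Ann.} \textbf{327} (2003) 271--292.

\bibitem{DT} \textbf{Driver B.K., Thalmaier A.}, Heat equation derivative
formulas for vector bundles, \textsl{J. Funct. Anal.} \textbf{183} (2001)
42--108.

\bibitem{GNS} \textbf{Grigor'yan A., Nadirashvili N., Sire Y.}, A lower bound
for the number of negative eigenvalues of Schr\"odinger operators,
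arXiv:1406.0317.

\bibitem{GNY} \textbf{Grigor'yan A., Netrusov Yu., Yau S.-T.}, Eigenvalues of
elliptic operators and geometric applications, \textsl{Surveys in Differential
Geometry} \textbf{IX} (2004) 147--218.

\bibitem{GL} \textbf{Gromov M., Lawson H.B.}, The classification of simply
connected manifolds of positive scalar curvature, \textsl{Ann. of Math.}
\textbf{111} (1980) 423--434.

\bibitem{HS} \textbf{Hanke B., Schick T.}, Enlargeability and index theory:
infinite covers, \textsl{K-Theory} \textbf{38} (2007) 23--33.

\bibitem{Her} \textbf{Hersch J.}, Quatre propri\'et\'es isop\'erim\'etriques de
membranes sph\'eriques homog\`enes, \textsl{C. R. Acad. Sci. Paris}
\textbf{270} (1970) A1645--A1648.

\bibitem{Hit} \textbf{Hitchin N.}, Harmonic spinors, \textsl{Adv. Math.}
\textbf{14} (1974) 1--55.

\bibitem{Hsu} \textbf{Hsu E.P.}, ``Stochastic analysis on manifolds'', AMS,
2002.

\bibitem{Kor} \textbf{Korevaar N.}, Upper bounds for eigenvalues of conformal
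metrics, \textsl{J. Differential Geom.} \textbf{37} (1993) 73--93.

\bibitem{LY} \textbf{Li P., Yau S.-T.}, On the parabolic kernel of the
Schr\"odinger operator, \textsl{Acta Math.} \textbf{156} (1986) 153--201.

\bibitem{RS} \textbf{Rosenberg J., Stolz S.}, Metrics of positive scalar
curvature and connections with surgery, \textsl{in:} ``Surveys on surgery
theory, Vol.~2'', Ann. of Math. Stud. \textbf{149} (2001) 353--386.

\bibitem{Stolz} \textbf{Stolz S.}, Simply connected manifolds of positive scalar
curvature, \textsl{Ann. of Math.} \textbf{136} (1992) 511--540.

\bibitem{WZ} \textbf{Wang J., Zhu B.}, Sharp bottom spectrum and scalar
curvature rigidity, arXiv:2408.08245.

\bibitem{YY} \textbf{Yang P., Yau S.-T.}, Eigenvalues of the Laplacian of
compact Riemann surfaces and minimal submanifolds, \textsl{Ann. Scuola Norm.
Sup. Pisa} \textbf{7} (1980) 55--63.

\end{thebibliography}
}
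\end{document}
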